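\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathcal{E}}

\begin{document}
\title{On Small Complete Arcs and Deep Holes of Short MDS Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle \pagestyle{plain}

\begin{abstract}
An MDS code of redundancy $r$ has a deep hole at distance $r$ exactly when the
columns of its parity check matrix form an incomplete arc. A complete arc in
$\PG(N,q)$ has more than $(N!\,q)^{1/N}$ points. For $N=2$, Kim and Vu matched
this bound up to a large power of $\log q$. We prove that for every fixed
$N\geqslant2$ and every $q$ there is a complete arc with $O((q\log q)^{1/N})$
points. This gives the conjectured bound $O(\sqrt{q\log q})$ in the plane, and
determines the length of the shortest non-extendable MDS code of any fixed
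redundancy up to a factor $O((\log q)^{1/N})$. The arcs come from Reed-Solomon
codes enlarged by one deep hole. The main ingredient is a small, nearly maximal
sum-free set that contains the graph of a random function.

\medskip\noindent
\textbf{Keywords:} MDS code, deep hole, complete arc, covering radius, sum-free set.
\end{abstract}

\section{Introduction}
The deep holes of an MDS code decide whether the code can be lengthened without
losing the MDS property.

\begin{definition}
A linear $[n,k]$ code over $\F_q$ is \emph{MDS} if its minimum distance is
$n-k+1$. Its \emph{redundancy} is $r=n-k$. For $D\subseteq\F_q$ with $|D|=n$,
the \emph{Reed-Solomon code} is the MDS code
\[
RS_q(D,k)=\{(f(a))_{a\in D}\mid f\in\F_q[x],\ \deg f<k\}.
\]
\end{definition}

The \emph{covering radius} of a code is the largest Hamming distance from a word
to the code, and the words attaining it are the \emph{deep holes}. The covering
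radius is at most $r$, with equality for $RS_q(D,k)$. Two words are
\emph{equivalent} if one differs from a nonzero multiple of the other by a
codeword.

\begin{definition}
An \emph{arc} in $\PG(N,q)$ is a set of at least $N+1$ points, any $N+1$ of which
are linearly independent. It is \emph{complete} if no larger arc contains it. We
write $t(N,q)$ for the smallest size of a complete arc.
\end{definition}

The columns of a parity check matrix of an MDS code form an arc in $\PG(r-1,q)$.
The code has a deep hole at distance $r$ if and only if this arc is incomplete
(Proposition~\ref{prop:crit}). Thus $t(r-1,q)$ is the shortest length at which an
MDS code of redundancy $r$ can fail to have such a deep hole.

\subsection{Related work}
Long codes are now well understood. Cheng, Li and Zhuang classified the deep
holes of Reed-Solomon codes of large dimension over prime fields.

\begin{theorem}[\cite{CLZ}]\label{thm:clz}
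Let $p$ be an odd prime and $|D|>k\geqslant\frac{p-1}{2}$. Every deep hole of
$RS_p(D,k)$ is equivalent to $x^k$ or to $\frac1{x-\delta}$ with
$\delta\in\F_p\setminus D$.
\end{theorem}

Kaipa \cite{Kaipa} extended this to all finite fields, with one exception for
even $q$ and $r=3$. The Cheng-Murray conjecture \cite{CM} on the case $D=\F_q$
was proved by Fang \cite{Fang}, and for $q>19683$ by Chen and Huang \cite{CH1}.
The MDS conjecture, which concerns the largest complete arcs, was proved for
prime $q$ by Ball \cite{Ball} and for even $q$ by Chen and Huang \cite{CH2}.

Much less is known about the smallest complete arcs. The hyperplanes spanned by a
complete arc cover the space, which gives
\begin{equation}\label{eq:lower}
t(N,q)>(N!\,q)^{1/N}.
\end{equation}
For $N=2$ this count goes back to Lunelli and Sce \cite{LS}. Zirilli \cite{Zir}
built arcs from the group law of a cubic curve. Sz\H{o}nyi \cite{Sz} and Voloch
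\cite{Vol} combined cosets in that group with the Weil bound. This method gives
complete arcs with about $q^{3/4}$ points for suitable $q$. Kim and Vu used a
semi-random process to obtain the following bound.

\begin{theorem}[\cite{KV}]
There is a constant $c$ such that every projective plane of sufficiently large
order $q$ has a complete arc with at most $\sqrt q\,(\log q)^c$ points.
\end{theorem}

Their proof gives $c=300$. Bartoli et al.\ \cite{BDF} conjectured, with extensive
computational support, that $t(2,q)=O(\sqrt{q\log q})$, and derived this from an
unproved hypothesis on a greedy algorithm. For fixed $N\geqslant3$ we know of no
earlier construction within a factor $q^{o(1)}$ of \eqref{eq:lower}.

If the arc condition is dropped, sets of size $O((q\log q)^{1/N})$ whose
hyperplanes cover the space are known. See Kov\'acs \cite{Kov} and Nagy
\cite{Nagy} for $N=2$, and Davydov, Marcugini and Pambianco \cite{DMP} in general.
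There are also subsets of a conic of size $O(\sqrt{q\log q})$ whose secants cover
all points other than those of the conic and its nucleus \cite{BDMP}. These are
arcs, but they are far from complete, since the rest of the conic can be added.

\subsection{Our result}
We show that the arc condition costs only a constant factor over the bounds just
quoted.

\begin{theorem}\label{thm:main}
For every $N\geqslant2$ there is a constant $C$ such that, for every prime power
$q$,
\[
t(N,q)\leqslant C\,(q\log q)^{1/N}.
\]
More generally, if $C(q\log q)^{1/N}\leqslant s\leqslant q/C$, then $\PG(N,q)$
has a complete arc whose size lies between $s/C$ and $Cs$.
\end{theorem}

By \eqref{eq:lower}, the exponent of $q$ is best possible. In coding terms, for
each $r\geqslant3$ there are MDS codes of redundancy $r$ and length
$O((q\log q)^{1/(r-1)})$ whose covering radius is less than $r$.

Our arc lies, apart from at most $5N$ points, on a nodal rational curve of degree
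$N+1$. It corresponds to a Reed-Solomon code enlarged by a deep hole that is a
linear combination of the two words $x^k$ and $1/x$ in Theorem~\ref{thm:clz}.
Such codes appear as twisted Reed-Solomon codes in \cite{BPR}. As in
\cite{Sz,Vol}, the points of the curve are handled by its group law, and the
other points by the Weil bound. As in \cite{Kov,BDMP}, the other points are
covered by a sparse random subset of the curve. The new step is to place this
random set inside a sum-free set of comparable size that is nearly maximal.
Small maximal sum-free sets without this flexibility are known for $N=2$; see
Haviv and Levy \cite{HL}.

The probabilistic part of the proof also shows how short a Reed-Solomon code can
be while the classification of Theorem~\ref{thm:clz} still holds. For $r=3$,
compare \cite{BDMP}.

\begin{theorem}\label{thm:rs}
For every $r\geqslant3$ there is a constant $C$ with the following property. Let
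$q$ be a prime power, odd if $r=3$, and let
$C(q\log q)^{1/(r-1)}\leqslant n\leqslant q$ and $k=n-r$. For all but a fraction
$1/q$ of the $n$-subsets $D\subseteq\F_q$, every deep hole of $RS_q(D,k)$ is
equivalent to $x^k$ or to $\frac1{x-\delta}$ with $\delta\in\F_q\setminus D$.
On the other hand, if $n>r$ and $\binom n{r-1}<q-1$, then no $n$-subset has this
property.
\end{theorem}

Section~\ref{sec:pre} collects the tools that we need.
Section~\ref{sec:con} constructs the arc. Sections~\ref{sec:main}
and~\ref{sec:rs} prove Theorems~\ref{thm:main} and~\ref{thm:rs}. Throughout,
$N\geqslant2$ is fixed and implied constants depend only on $N$, unless a
statement introduces further constants. We write $e_j$ for the $j$-th elementary
symmetric polynomial.

\section{Preliminaries}\label{sec:pre}
\subsection{A criterion for deep holes of linear MDS codes}
A point of $\PG(N,q)$ is \emph{covered} by a set if it lies in the span of at
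most $N$ points of the set. An arc is complete if and only if it covers every
point. The following fact is standard (see \cite{Kaipa}). It is proved in
Appendix~A together with \eqref{eq:lower}.

\begin{proposition}\label{prop:crit}
Let $\mathsf H$ be a parity check matrix of an MDS code of redundancy $r$. A word
$u$ is at distance $r$ from the code if and only if $\mathsf Hu$ is nonzero and
its point is not covered by the columns of $\mathsf H$.
\end{proposition}

Let $\X$ be a set of at most $q$ points of $\PG(N,q)$ such that any $N$ of them
are independent and no hyperplane contains more than $N+1$ of them. Fix a point
$\lambda\notin\X$. An $N$-subset of $\X$ is \emph{minimal} if its span contains
$\lambda$ and the span of no proper subset does. An $(N-2)$-subset $Y$ is
\emph{degenerate} if $\lambda\in\langle Y,P\rangle$ for some $P\in\X$.

\begin{lemma}\label{lem:min}
Every $(N-1)$-subset of $\X$ lies in at most two minimal sets. If there are $b$
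degenerate sets, then at most $3bq$ non-minimal $N$-subsets have $\lambda$ in
their span.
\end{lemma}
\begin{proof}
If an $(N-1)$-set $Z$ lies in a minimal set, then that set spans the hyperplane
$\langle Z,\lambda\rangle$. This hyperplane contains at most two more points
of $\X$.

Now suppose that $|Z|=N-1$ and $\lambda\in\langle Z\rangle$. Choose $z\in Z$ with
a nonzero coefficient in $\lambda$, and put $Y=Z\setminus\{z\}$. Then $Y$ is
degenerate and $\langle Z\rangle=\langle Y,\lambda\rangle$, so $Y$ leaves at most
three choices for $z$. Hence there are at most $3b$ such sets $Z$, and each lies
in at most $q$ sets of size $N$. \qed
\end{proof}

For $\lambda=(\lambda_0,\ldots,\lambda_N)$ and variables
$y=(y_1,\ldots,y_{N-2})$, put $\lambda_{N+1}=0$ and
\begin{equation}\label{eq:a}
a_i(y)=\sum_{j=0}^{N-2}\lambda_{i+j}\,e_j(y),\qquad 0\leqslant i\leqslant3.
\end{equation}
These polynomials have degree at most one in each variable. When $N=2$, the tuple
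$y$ is empty and $a_i=\lambda_i$.

\begin{lemma}\label{lem:square}
Let $f_1,f_2,f_3$ have degree at most one in each variable. If $f_1f_3=f_2^2\ne0$,
then $f_1=cf_2$ and $f_2=cf_3$ for a nonzero constant $c$.
\end{lemma}
\begin{proof}
All three polynomials are squarefree. So $f_1$ and $f_3$ both have exactly the
irreducible factors of $f_2$. \qed
\end{proof}

\subsection{Some results on character sums and probability}
We use the Hasse-Weil bound and its version for multiplicative characters.

\begin{theorem}[Weil; see \cite{Per}]\label{thm:weil}
Let $Y$ be a smooth, projective, absolutely irreducible curve of genus $g$ over
$\F_q$. Then $\bigl||Y(\F_q)|-q-1\bigr|\leqslant2g\sqrt q$. Let $\chi$ be a
multiplicative character of order $M$. Suppose that $f\in\F_q(Y)$ has $z\geqslant1$
distinct zeros and poles over $\overline\F_q$ and is not an $M$-th power in
$\overline\F_q(Y)$. Then the sum of $\chi(f)$ over the rational points that are
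not zeros or poles has absolute value at most $(2g-2+z)\sqrt q$.
\end{theorem}

The next inequality is Janson's form of Suen's inequality.

\begin{theorem}[{\cite[Theorem 3]{Jan}}]\label{thm:suen}
Let $(I_e)$ be finitely many indicator variables. Let $\sim$ be a graph on their
indices such that any two disjoint subfamilies with no edge between them are
independent. Put
\[
\mu=\sum_e\mathbb EI_e,\qquad
\Delta=\sum_{\{e,f\}:\,e\sim f}\mathbb E[I_eI_f],\qquad
\delta^*=\max_e\sum_{f\sim e}\mathbb EI_f .
\]
Then
$\Pr[\sum_eI_e=0]\leqslant
\exp\bigl(-\min\{\mu^2/(8\Delta),\ \mu/(6\delta^*),\ \mu/2\}\bigr)$.
\end{theorem}

\begin{corollary}\label{cor:hit}
Let $V$ be a set of at most $q$ elements, divided into blocks of size at most
$\ell$, where $1\leqslant\ell\leqslant q$. Form a random set $U$ by taking at most
one element from each block, independently for different blocks, so that each
element is taken with probability $1/\ell$.

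Let $\mathcal H$ be a family of at least $cq^{N-1}$ subsets of $V$ of size $N$,
each meeting every block at most once. Suppose that every $(N-1)$-subset lies in
at most two members of $\mathcal H$. Put $\sigma=q/\ell$. Then
\[
\Pr[U\text{ contains no member of }\mathcal H]
\leqslant\exp\bigl(-c'\min\{\sigma,\ \sigma^N/q\}\bigr),
\]
where $c'>0$ depends only on $c$ and $N$.
\end{corollary}
\begin{proof}
Let $I_e$ indicate that $e\subseteq U$, and let $e\sim f$ when $e\ne f$ meet a
common block. Then $\mu=|\mathcal H|\ell^{-N}\geqslant c\sigma^N/q$.

For $1\leqslant j\leqslant N-1$, a $j$-set lies in at most $2q^{N-1-j}$ members.
Taking $j=1$ gives
\[
\delta^*\leqslant N\ell\cdot2q^{N-2}\ell^{-N}=2N\sigma^{N-1}/q .
\]
If $e\sim f$ are disjoint, they contain different elements of one block, so
$I_eI_f=0$. If $|e\cap f|=j\geqslant1$, then
$\mathbb E[I_eI_f]\leqslant\ell^{-(2N-j)}$. Therefore
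\[
\Delta=O\Bigl(\mu\sum_{j=1}^{N-1}q^{N-1-j}\ell^{-(N-j)}\Bigr)
=O(\mu\,\sigma^{N-1}/q).
\]
So $\mu^2/\Delta$ and $\mu/\delta^*$ are both $\Omega(\sigma)$, and
Theorem~\ref{thm:suen} applies. \qed
\end{proof}

\section{Construction of the arc}\label{sec:con}
We first reduce the arc condition to an additive condition in a cyclic group of
order $q-1$. We then solve the additive problem in a cyclic group of convenient
order, and transfer the solution.

\subsection{The curve}
Fix $\kappa\in\F_q^*$. For $x\in\F_q^*$ put
\[
P(x)=\bigl(x^{N+1}+(-1)^{N+1}\kappa,\ -x^N,\ x^{N-1},\ \ldots,\ (-1)^Nx\bigr),
\]
and let $\X=\{P(x)\mid x\in\F_q^*\}\subset\PG(N,q)$. The last $N$ coordinates show
that any $N$ of these points are independent. A hyperplane contains at most $N+1$
of them. If $\lambda=P(x)$ and $x_0x_1\cdots x_N=\kappa$, then
\begin{equation}\label{eq:prod}
\sum_{j=0}^N\lambda_je_j(x_0,\ldots,x_N)=\prod_{i=0}^N(x-x_i).
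\end{equation}
Hence, for distinct $x_1,\ldots,x_N\in\F_q^*$, the points $P(x_1),\ldots,P(x_N)$
span the hyperplane
\begin{equation}\label{eq:hyp}
\sum_{j=0}^N\lambda_je_j(x_0,\ldots,x_N)=0,\qquad
x_0=\frac{\kappa}{x_1\cdots x_N}.
\end{equation}
This hyperplane meets $\X$ exactly in $P(x_0),\ldots,P(x_N)$. So $N+1$ distinct
points of $\X$ are dependent if and only if the product of their parameters
is $\kappa$.

\begin{remark}
After division by $x$, the coordinates of $P(x)$ are, up to sign,
$1,x,\ldots,x^{N-1}$ and $u=x^N+(-1)^{N+1}\kappa/x$. Thus, for
$D\subseteq\F_q^*$ with $|D|>N$, the set $P(D)$ is an arc exactly when $u$ is a
deep hole of $RS_q(D,N)$.
\end{remark}

\subsection{A nearly maximal sum-free set}
The elements of our set have \emph{levels} $0,1,\ldots,N$. A group $\Gamma$ of
bounded order controls which combinations of levels can occur in a relation.
Consider the following sets $I$ of levels, each with a threshold $t_I$:
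\begin{itemize}
\item $I=\{i\}$ with $1\leqslant i\leqslant N$, and $t_I=N-1$;
\item $I=\{i,j\}$ with $1\leqslant i<j\leqslant N$, and $t_I=N-2$ (omitted if $N=2$);
\item $I=\{0,i\}$ with $1\leqslant i\leqslant N$, and $t_I=1$.
\end{itemize}
A sequence of levels is \emph{rich} if, for each such $I$, at least $t_I$ of its
entries lie outside $I$.

Fix distinct primes $m_I>N^2$, depending only on $N$, and put
$w_I=\lceil(m_I-1)/t_I\rceil$. Since $m_I-1>(t_I-1)^2$, we have
\begin{equation}\label{eq:w}
(t_I-1)w_I<m_I-1\leqslant t_Iw_I .
\end{equation}
Let $\Gamma=\prod_I\Z/m_I\Z$ and $\tau=(-1,\ldots,-1)\in\Gamma$. For a level $j$
put
\[
\Gamma_j=\{\gamma\in\Gamma\mid \gamma_I=0\text{ if }j\in I,\quad
\gamma_I\in\{0,1,\ldots,w_I\}\text{ if }j\notin I\}.
\]

\begin{lemma}\label{lem:rich}
If $(j_1,\ldots,j_v)$ is rich, then $\Gamma_{j_1}+\cdots+\Gamma_{j_v}=\Gamma$.
Otherwise this sumset does not contain $\tau$.
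\end{lemma}
\begin{proof}
The sumset is a direct product. Its $I$-th factor is $\{0,\ldots,bw_I\}$ modulo
$m_I$, where $b$ is the number of entries outside $I$. By \eqref{eq:w}, this
factor is everything if $b\geqslant t_I$, and it misses $-1$ if $b<t_I$. \qed
\end{proof}

Let $p_1,\ldots,p_N$ be distinct odd primes, different from all the $m_I$. Put
$H_i=\Z/p_i\Z$ and $H=H_1\times\cdots\times H_N$. Let
\[
\varphi:H_N\setminus\{0\}\longrightarrow H_1\times\cdots\times H_{N-1}
\]
be an \emph{arbitrary} function with $\varphi(-h)=-\varphi(h)$. Define subsets of
$H$ as follows:
\begin{itemize}
\item $B_0=\{0\}$;
\item for $1\leqslant i<N$, the set $B_i$ consists of the nonzero elements of the
$i$-th coordinate axis;
\item $B_N=\{(\varphi(h),h)\mid h\ne0\}$.
\end{itemize}
Put $B=B_0\cup\cdots\cup B_N$. Then $B=-B$ and $|B|\leqslant p_1+\cdots+p_N$.
Finally, let
\[
S=\bigcup_{j=0}^N\Gamma_j\times B_j\ \subset\ G=\Gamma\times H .
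\]
The elements of $\Gamma_j\times B_j$ have level $j$.

\begin{proposition}\label{prop:sumfree}
Allowing repeated summands, the following statements hold.
\begin{enumerate}
\item[(a)] No $N+1$ elements of $S$ have sum $(\tau,0)$.
\item[(b)] If $(\gamma,y)\in G$ and $y\notin B$, then some $N$ elements of $S$
have sum $(\tau,0)-(\gamma,y)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Suppose that there are such elements. By Lemma~\ref{lem:rich}, their $N+1$
levels form a rich sequence. The sets $\{i\}$ show that no nonzero level occurs
three times. The sets $\{i,j\}$ show that at most one nonzero level occurs twice;
for $N=2$ this is automatic. The sets $\{0,i\}$ show that at least two different
nonzero levels occur.

Let $i$ be the highest level present. Only the elements of level $i$ have a
nonzero $H_i$-coordinate. So there are two of them, with opposite
$H_i$-coordinates. Since $\varphi$ is odd, their $H$-components cancel
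completely. Among the remaining elements, the highest level $j$ is nonzero and
occurs once. The $H_j$-coordinate of the sum is therefore nonzero, a
contradiction.

(b) Write $-y=b_1+\cdots+b_N$ with $b_i\in B_i\cup\{0\}$, choosing $b_N$ first.
At least two of the $b_i$ are nonzero, because $y\notin B$. Give $b_i$ the level
$i$ if $b_i\ne0$, and the level $0$ otherwise. In this sequence of $N$ levels, no
nonzero level is repeated and at least two nonzero levels occur. So it is rich.
By Lemma~\ref{lem:rich}, the $\Gamma$-components can be chosen to have sum
$\tau-\gamma$. \qed
\end{proof}

\textbf{Example 1.} Let $N=2$. A sequence is rich exactly when it contains both
$1$ and $2$. So only the level patterns $(0,1,2)$, $(1,1,2)$ and $(1,2,2)$ can
reach $\tau$. In the first two patterns the $H_2$-coordinate of the sum is
nonzero. In the third, the $H$-component of the sum is
$(b+\varphi(h)+\varphi(h'),\,h+h')$ with $b\ne0$, which never vanishes. On the
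other hand, $B_1+B_2$ contains every element of $H$ outside $B$. The function
$\varphi$ plays no role in either fact, so we are free to choose it at random.

\subsection{Transfer to the multiplicative group}
The group $G$ is cyclic of order $L=|\Gamma|\,p_1\cdots p_N$. We identify it with
$\Z/L\Z$ by the Chinese remainder theorem. Let $\tau_0\in[0,L)$ be the integer
representing $(\tau,0)$. Put $M=q-1$ and assume that
\begin{equation}\label{eq:L}
L\leqslant M/(20N^3).
\end{equation}
With $w=2M/(2N+3)$, define
\begin{align*}
A&=\{x\in\Z\mid |x|\leqslant w,\ x\bmod L\in S\},\\
\hat A&=\{x\in\Z\mid -M/2<x\leqslant M/2,\ x\bmod L\in\Gamma\times B\}.
\end{align*}
Then $A\subseteq\hat A$. Since $L\leqslant w$, we have
\begin{equation}\label{eq:size}
p_N-1\leqslant|A|\leqslant|\hat A|\leqslant(M/L+1)\,|\Gamma|\,(p_1+\cdots+p_N).
\end{equation}
Fix a generator $g$ of $\F_q^*$ and take $\kappa=g^{\tau_0}$.

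\begin{proposition}\label{prop:arc}
The set $K_0=\{P(g^x)\mid x\in A\}$ is an arc. It covers every point $P(g^z)$
with $-M/2<z\leqslant M/2$ and $z\notin\hat A$.
\end{proposition}
\begin{proof}
The elements of $A$ are distinct modulo $M$. Suppose that $N+1$ of them have sum
congruent to $\tau_0$ modulo $M$. Since $(N+1)w+L<M$, the sum equals $\tau_0$ in
$\Z$. Reducing modulo $L$ contradicts Proposition~\ref{prop:sumfree}(a). So $K_0$
is an arc.

Let $z\notin\hat A$ be as in the statement. By
Proposition~\ref{prop:sumfree}(b), there are $s_1,\ldots,s_N\in S$ with
$z+s_1+\cdots+s_N\equiv\tau_0\pmod L$. Put $v=(\tau_0-z)/N$. For $1\leqslant i<N$,
let $x_i$ be the integer in $[v+iL,\,v+(i+1)L)$ congruent to $s_i$. Put
$x_N=\tau_0-z-x_1-\cdots-x_{N-1}$. Then $x_N\equiv s_N$ and $v-N^2L<x_N<v$. So the
$x_i$ are distinct, and by \eqref{eq:L},
\[
|x_i|\leqslant\frac M{2N}+(N^2+1)L\leqslant\frac M{2N}+\frac M{16N}\leqslant w .
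\]
Thus $x_1,\ldots,x_N\in A$ and $g^zg^{x_1}\cdots g^{x_N}=\kappa$. By
\eqref{eq:hyp}, the point $P(g^z)$ is covered. \qed
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
It remains to choose $\varphi$ so that $K_0$ covers the points off $\X$. We may
ignore a bounded number of hyperplanes, because an arc has at most $N$ points in
each. Put
\[
\E=\{\lambda\in\PG(N,q)\mid\lambda_1\lambda_2(\lambda_1^3-\kappa\lambda_2^3)=0\}.
\]
This set is a union of at most five hyperplanes.

For $V\subseteq\F_q^*$, expand the indicator function of $V$ in multiplicative
characters, and let $\|V\|$ be the sum of the absolute values of the
coefficients. We begin with a count in the plane.

\begin{lemma}\label{lem:plane}
Let $\alpha_0\in\F_q$ and $\alpha_1,\alpha_2,\nu\in\F_q^*$ satisfy
\[
\alpha_1^3\ne\nu\alpha_2^3,\qquad
\alpha_0\alpha_1\alpha_2\ne\alpha_1^3+\nu\alpha_2^3 .
\]
Let $V_1,V_2\subseteq\F_q^*$ be disjoint and nonempty. Then at least
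\[
|V_1||V_2|/q-O(\sqrt q\,\|V_1\|\,\|V_2\|)
\]
pairs $(x_1,x_2)\in V_1\times V_2$ satisfy, with $x_0=\nu/(x_1x_2)$,
\begin{equation}\label{eq:plane}
\alpha_0+\alpha_1e_1(x_0,x_1,x_2)+\alpha_2e_2(x_0,x_1,x_2)=0 .
\end{equation}
\end{lemma}
\begin{proof}
Put $f=x^3-(\alpha_0/\alpha_2)x-\nu$, $d=x(\alpha_2x+\alpha_1)$ and
$a=-\alpha_1/\alpha_2$. For every $t$, the three roots of $f-td$ have product
$\nu$ and satisfy \eqref{eq:plane}. The second hypothesis says that $f(a)\ne0$.
So $R=f/d$ is a rational function of degree three with simple poles at $0$, $a$
and $\infty$. In particular it is separable.

Let $Y$ be the curve
\[
F(x_1,x_2)=\frac{f(x_1)d(x_2)-f(x_2)d(x_1)}{x_1-x_2}=0,
\]
of bidegree $(2,2)$. Every point of $Y$ in $V_1\times V_2$ with $x_1,x_2\ne a$
gives two distinct roots of some $f-td$, and hence a solution of
\eqref{eq:plane}.

We claim that $Y$ is absolutely irreducible. Since $f$ and $d$ are coprime, $F$
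has no factor in one variable alone. If $F$ were reducible, the other two
conjugates of $x$ over $\overline\F_q(R)$ would lie in $\overline\F_q(x)$. The
extension would then be cyclic, generated by a M\"obius map that permutes the
poles $0,\infty,a$ cyclically. The three conjugates would be
\[
x,\qquad \frac{a(x-a)}x,\qquad \frac{-a^2}{x-a}.
\]
Their product is $-a^3$, and it is also $\nu$. This gives
$\alpha_1^3=\nu\alpha_2^3$, contrary to the first hypothesis. The claim follows.

The smooth model of $Y$ has genus at most one, and it differs from $Y$ in $O(1)$
points. On it, $x_1$ and $x_2$ have $O(1)$ zeros and poles. Since
$F(0,x_2)=\nu(\alpha_2x_2+\alpha_1)$, the point $(0,a)$ is smooth, with local
parameter $x_1$. By symmetry, $(a,0)$ is smooth with local parameter $x_2$. So
$x_1^ux_2^v$ has order $u$ at $(0,a)$ and order $v$ at $(a,0)$. It is therefore
not an $M$-th power when $0\leqslant u,v<M$ and $(u,v)\ne(0,0)$.

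Let $\chi$ have order $M$. By Theorem~\ref{thm:weil}, the sum of
$\chi^u(x_1)\chi^v(x_2)$ over the points of $Y$ in $(\F_q^*)^2$ is $O(\sqrt q)$
for these $(u,v)$, and it is $q+O(\sqrt q)$ for $(u,v)=(0,0)$. Expand the
indicator functions of $V_1$ and $V_2$. Their constant coefficients are $|V_i|/M$,
and $\|V_i\|\geqslant1$. The bound follows. \qed
\end{proof}

To reduce to the plane, fix $N-2$ parameters $y=(y_1,\ldots,y_{N-2})$, all
nonzero, and put $\pi=y_1\cdots y_{N-2}$. In the notation of \eqref{eq:a}, the
equation \eqref{eq:hyp} for the parameters $x_1,x_2,y_1,\ldots,y_{N-2}$ is exactly
\eqref{eq:plane} with
\begin{equation}\label{eq:alpha}
\nu=\kappa/\pi,\qquad \alpha_0=a_0+\nu a_3,\qquad \alpha_1=a_1,\qquad\alpha_2=a_2 .
\end{equation}
Define a polynomial in $y$ by
\[
\Psi_\lambda=\pi\,(\alpha_0\alpha_1\alpha_2-\alpha_1^3-\nu\alpha_2^3)
=\pi a_1(a_0a_2-a_1^2)+\kappa a_2(a_1a_3-a_2^2).
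\]

\begin{lemma}\label{lem:psi}
If $\lambda\in\langle P(y_1),\ldots,P(y_{N-2}),P(x)\rangle$ for some
$x\in\F_q^*$, then $\Psi_\lambda(y)=0$. If $\lambda\notin\X\cup\E$, then
$\Psi_\lambda$ is not the zero polynomial.
\end{lemma}
\begin{proof}
The triple $(\alpha_0,\alpha_1,\alpha_2)$ is linear in $\lambda$. By
\eqref{eq:prod}, for $\lambda=P(x)$ it equals
\[
\prod_i(x-y_i)\cdot(x^3-\nu,\ -x^2,\ x).
\]
So it vanishes for $\lambda=P(y_i)$. Every multiple of $(x^3-\nu,-x^2,x)$
satisfies $\alpha_0\alpha_1\alpha_2=\alpha_1^3+\nu\alpha_2^3$, which proves the
first assertion. The same computation over $\overline\F_q$ shows that
$\Psi_{P(x)}$ is the zero polynomial.

Now suppose that $\lambda\notin\E$ and $\Psi_\lambda=0$. We claim that there is
$c\ne0$ with $\lambda_j=c\lambda_{j+1}$ for $1\leqslant j<N$. For $N=2$ this is
clear. For $N\geqslant3$, put $y_{N-2}=0$. Then $\pi=0$, while $a_2\ne0$ because
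its constant term is $\lambda_2$. Hence $a_1a_3=a_2^2$ as polynomials in
$y_1,\ldots,y_{N-3}$. Apply Lemma~\ref{lem:square} and compare the coefficients
of $e_0,\ldots,e_{N-3}$. The claim follows.

After scaling, $\lambda$ therefore agrees with $P(-c)$ except possibly in the
coordinate $\lambda_0$. The polynomial $\Psi_\lambda$ is an affine function of
$\lambda_0$, with coefficient $\pi a_1a_2\ne0$. It is zero for both $\lambda$ and
$P(-c)$. So $\lambda=P(-c)\in\X$. \qed
\end{proof}

We identify a subset of $\F_q^*$ with its image in $\X$.

\begin{lemma}\label{lem:count}
Let $V_1,V_2\subseteq\F_q^*$ be disjoint, with $|V_i|=\Omega(q)$ and
$\|V_i\|=O(\log^2q)$, and let $q$ be sufficiently large. For every
$\lambda\notin\X\cup\E$ there are $\Omega(q^{N-1})$ minimal subsets of
$V_1\cup V_2$ that meet both $V_1$ and $V_2$.
\end{lemma}
\begin{proof}
The polynomials $a_1$, $a_2$ and $\pi a_1^3-\kappa a_2^3$ have nonzero constant
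terms, since $\lambda\notin\E$. By Lemma~\ref{lem:psi},
\[
\Phi=a_1a_2\,(\pi a_1^3-\kappa a_2^3)\,\Psi_\lambda
\]
is a nonzero polynomial of bounded degree. It has $O(q^{N-3})$ zeros in
$\F_q^{N-2}$, and none if $N=2$. So there are $\Omega(q^{N-2})$ tuples
$y\in V_1^{N-2}$ with distinct entries and $\Phi(y)\ne0$.

For each such $y$, the numbers \eqref{eq:alpha} satisfy the hypotheses of
Lemma~\ref{lem:plane}. That lemma gives $\Omega(q)$ pairs
$(x_1,x_2)\in V_1\times V_2$. Only $O(1)$ of the pairs found there contain an
entry of $y$, since they lie on an irreducible curve of bidegree $(2,2)$. We
obtain $\Omega(q^{N-1})$ sets of size $N$ whose span contains $\lambda$.

By Lemma~\ref{lem:psi}, each degenerate set is a zero of $\Psi_\lambda$. So by
Lemma~\ref{lem:min}, only $O(q^{N-2})$ of our sets fail to be minimal. \qed
\end{proof}

\begin{proof}[of Theorem \ref{thm:main}]
Let $C(q\log q)^{1/N}\leqslant s\leqslant q/C$, where $C$ is large. Then $q$, $s$
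and $q/s$ are all large. No implied constant below depends on $C$.

\smallskip\noindent
\textbf{Choice of the primes.}
Put $T=(q/s)^{1/(N-1)}$, so that $T\leqslant s$. By Bertrand's postulate, choose
primes $p_i\in(2^{i-1}T,2^iT]$ for $1\leqslant i<N$. Then
$\ell=p_1\cdots p_{N-1}=\Theta(q/s)$.

Put $T'=M/(20N^3|\Gamma|\ell)=\Theta(s)$. The interval $(2^{-N}T',T']$ contains at
least $N$ primes. Let $p_N$ be one of them that differs from
$p_1,\ldots,p_{N-1}$. All these primes exceed every $m_I$. Moreover
\eqref{eq:L} holds and $L=\Theta(q)$. By \eqref{eq:size}, for every $\varphi$,
\begin{equation}\label{eq:theta}
|A|=\Theta(s),\qquad|\hat A|=\Theta(s).
\end{equation}
The element $\kappa$, the curve $\X$ and the set $\E$ do not depend on $\varphi$.

\smallskip\noindent
\textbf{Choice of $\varphi$.}
Choose the values $\varphi(h)$ for $1\leqslant h<p_N/2$ independently and
uniformly, and extend $\varphi$ to an odd function. Let
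\[
V=\{x\in\Z\mid 0\leqslant x<L,\quad x\equiv0 \!\!\pmod{|\Gamma|},\quad
1\leqslant(x\bmod p_N)<p_N/2\}.
\]
Divide $V$ into blocks according to $h=x\bmod p_N$. Each block has $\ell$
elements, one for each element of $H_1\times\cdots\times H_{N-1}$. Since
$0\in\Gamma_N$, the set $A$ contains exactly one element of the block $h$, namely
the one corresponding to $\varphi(h)$. So $U=A\cap V$ is a random set as in
Corollary~\ref{cor:hit}, with $\sigma=q/\ell=\Theta(s)$.

Let $V_1$ be the union of the blocks with $h<p_N/4$, and let $V_2$ be the union of
the others. View them in $\F_q^*$ through $x\mapsto g^x$. Both have size
$\Omega(q)$.

The indicator function of $V_i$ is the product of those of $[0,L)$, of the
multiples of $|\Gamma|$, and of an interval modulo $p_N$. The product of the last
two is a combination of exponentials $e^{2\pi\mathrm i\theta x}$ whose
coefficients have total absolute value $O(\log q)$. For each real $\theta$,
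summing geometric series shows that the Fourier coefficients of
$1_{[0,L)}(x)e^{2\pi\mathrm i\theta x}$ on $\Z/M\Z$ have total absolute value
$O(\log q)$. Hence $\|V_i\|=O(\log^2q)$.

Fix $\lambda\notin\X\cup\E$, and let $\mathcal H$ be the family of minimal sets
given by Lemma~\ref{lem:count}. By Lemma~\ref{lem:min}, each $(N-1)$-set lies in
at most two members. If $N=2$, no member has two elements in one block, since each
member meets both $V_1$ and $V_2$. If $N\geqslant3$, the number of members with
two elements in one block is at most
$q\ell\cdot2q^{N-3}=O(q^{N-1}/s)$, and we discard them. By
Corollary~\ref{cor:hit}, the probability that $K_0$ does not cover $\lambda$ is at
most
\[
\exp\bigl(-\Omega(\min\{s,\ s^N/q\})\bigr)\leqslant q^{-N-2},
\]
once $C$ is large enough. There are fewer than $2q^N$ points. So for some
$\varphi$, the arc $K_0$ covers every point outside $\X\cup\E$.

\smallskip\noindent
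\textbf{Completion.}
Fix such a $\varphi$, and let $K$ be any complete arc containing $K_0$. A point of
$K\setminus K_0$ is not covered by $K_0$. So there are two cases for a point
of $K$.

\noindent
\textbf{Case 1.} The point lies on $\X$. By Proposition~\ref{prop:arc}, it is
$P(g^z)$ for some $z\in\hat A$.

\noindent
\textbf{Case 2.} The point lies in $\E$. There are at most $5N$ such points.

Hence $|A|\leqslant|K|\leqslant|\hat A|+5N$, and $|K|=\Theta(s)$ by
\eqref{eq:theta}. This proves the second assertion of the theorem. For large $q$,
the first follows by taking $s=C(q\log q)^{1/N}$. Enlarging the constant accounts
for the finitely many remaining $q$. \qed
\end{proof}

\section{Proof of Theorem \ref{thm:rs}}\label{sec:rs}
\begin{proof}
Put $N=r-1$. Consider the normal rational curve formed by
\[
Q(x)=(x^N,-x^{N-1},\ldots,(-1)^N)\quad(x\in\F_q),\qquad Q(\infty)=(1,0,\ldots,0).
\]
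Let $\psi=\prod_{a\in D}(x-a)$. The vectors $Q(a)/\psi'(a)$, $a\in D$, are the
columns of a parity check matrix of $RS_q(D,k)$. By Lagrange interpolation, $x^k$
has syndrome $Q(\infty)$, and $\frac1{x-\delta}$ has syndrome
$-Q(\delta)/\psi(\delta)$. So by Proposition~\ref{prop:crit}, the stated
classification holds if and only if $Q(D)$ covers every point off the curve.

There are at least $(q-1)\theta$ such points, where $\theta=(q^N-1)/(q-1)$ is the
size of a hyperplane. So the classification forces $\binom nN\geqslant q-1$. This
proves the last assertion.

Fix $\lambda$ off the curve. The span of
$Q(x_1),Q(x_2),Q(y_1),\ldots,Q(y_{N-2})$, for distinct parameters, contains
$\lambda$ if and only if
\begin{equation}\label{eq:inv}
a_0+a_1(x_1+x_2)+a_2x_1x_2=0 .
\end{equation}
If $y$ is degenerate for the set $Q(\F_q)$, then $(a_0,a_1,a_2)$ is a multiple of
some $(x^2,-x,1)$. So $y$ is a zero of $\Psi=a_0a_2-a_1^2$. Suppose that $\Psi$
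is the zero polynomial. There are two cases.

\noindent
\textbf{Case 1.} If $a_1\ne0$, Lemma~\ref{lem:square} gives
$\lambda_j=c\lambda_{j+1}$ for $0\leqslant j<N$. Then $\lambda$ is the point
$Q(-c)$.

\noindent
\textbf{Case 2.} If $a_1=0$, then $\lambda_1=\cdots=\lambda_{N-1}=0$, and
$a_0a_2=0$ gives $\lambda_0\lambda_N=0$. Then $\lambda$ is $Q(0)$ or $Q(\infty)$.

Both cases are excluded, so $\Psi\ne0$. When $\Psi(y)\ne0$, equation
\eqref{eq:inv} defines a M\"obius map $x_1\mapsto x_2$. This map is the identity
only if $q$ is even and $a_0(y)=a_2(y)=0$. If $q$ is even then $N\geqslant3$, so
$a_0$ and $a_2$ together involve every $\lambda_j$, and one of them is a nonzero
polynomial. Hence $\Omega(q^{N-2})$ tuples $y$ with distinct entries each give
$q-O(1)$ solutions with all $N$ parameters distinct. By Lemma~\ref{lem:min}, there
are $\Omega(q^{N-1})$ minimal sets.

Apply Corollary~\ref{cor:hit} to $V=\F_q$, with blocks of size one and
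$\ell=2q/n$. For large $C$, the random set $U$ covers every point off the curve
except with probability $1/(2q)$. By the Chernoff bound, $|U|\leqslant n$ except
with probability $1/(2q)$. Conditioned on $|U|\leqslant n$, a uniformly random
$n$-set containing $U$ is a uniformly random $n$-subset of $\F_q$. It covers all
the points that $U$ covers. The proportion of good sets $D$ is therefore at least
$1-1/q$. \qed
\end{proof}

\section{Concluding Remarks}
For every fixed $N$ we have shown that
\[
(N!\,q)^{1/N}<t(N,q)=O\bigl((q\log q)^{1/N}\bigr).
\]
We have not decided whether the logarithm is necessary. It comes only from the
random choice of $\varphi$, since the additive construction works with
$O(q^{1/N})$ points. For $N=2$ and prime $q$, we do not know how to remove it even
without the arc condition. We made no attempt to optimize the dependence on $N$.
The proof uses the field structure, so it does not improve the bound of Kim and
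Vu for non-Desarguesian planes.

\appendix
\section{Proof of Proposition \ref{prop:crit}}
\begin{proof}
The distance from $u$ to the code is the smallest weight of a vector $v$ with
$\mathsf Hv=\mathsf Hu$. This is the smallest number of columns of $\mathsf H$
whose span contains $\mathsf Hu$. Any $r$ columns form a basis, so the number is
at most $r$. It equals $r$ exactly when $\mathsf Hu$ lies in the span of no $r-1$
columns.

For \eqref{eq:lower}, a complete arc with $n$ points in $\PG(N,q)$ spans
$\binom nN$ hyperplanes, and these cover the space. The space has more than $q$
times as many points as a hyperplane. Hence $n^N/N!\geqslant\binom nN>q$. \qed
\end{proof}
\end{document}
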